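# Einstein–Vlasov bifurcations of the Kerr spacetime for all spins and all stationary clouds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every stationary axisymmetric Vlasov field of finite particle number on a Kerr exterior with $|a|\le M$ is tangent to a curve of stationary, axisymmetric, asymptotically flat black hole solutions of the Einstein–Vlasov system. The field may depend on the Carter constant. The metrics are smooth up to the horizon, which is degenerate when $|a|=M$. This extends a theorem of Jabiri, which covers $0<|a|<M$ and functions of the energy and the angular momentum. For smooth functions of that kind our curve is smooth, and we show that a smooth curve does not exist in general. The proof combines KAM theory, velocity averaging and a null structure of the field equations at the extremal horizon.

## 1 Introduction

### 1.1 Relativistic kinetic theory

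Stars orbiting a massive black hole rarely collide. They are therefore described by a density $f\ge0$ on the unit mass shell which is constant along geodesics. If the second moments of $f$ form the energy-momentum tensor in $\mathrm{Ric}-\frac12Rg=8\pi T$, one obtains the Einstein–Vlasov (EV) system. See [1] for a survey.

### 1.2 Steady states of the EV system

Spherically symmetric steady states were constructed by Rein and Rendall [18], and with a central black hole by Rein [17] and Jabiri [14]. Andréasson, Kunze and Rein [2] found rotating states without horizons. Jabiri [15] constructed matter shells bifurcating from Kerr for $0<|a|<M$, with a $C^{2,\alpha}$ extension to the horizon. Her distribution functions depend on the energy $E$ and the axial angular momentum $L$. They are supported on values of $(E,L)$ for which the allowed region has a compact component.

That theorem leaves two cases open. The first is the extremal one, for which black holes surrounded by matter have been computed numerically [3]. The second concerns the Carter constant $Q$ [5]. A stationary axisymmetric test field on Kerr is an arbitrary function of $(E,L,Q)$ on the bound orbits; see Rioseco and Sarbach [19]. But $Q$ has no counterpart in the perturbed metric. We know of no earlier existence proof in either case.

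### 1.3 The main result

Let $g_K$ be the Kerr metric with $M>0$ and $|a|\le M$. A *cloud* is a stationary axisymmetric solution $F\ge0$ of the Vlasov equation on its exterior with finite particle number, that is, $F\in L^1(\Gamma)$. The phase space $\Gamma$, the orbit space $\mathscr B$ and the metric perturbation $h$ are defined in Section 3.

**Theorem 1.** *Let $|a|\le M$ and let $F$ be any cloud. There are $\delta_0>0$ and stationary axisymmetric solutions $(g_\delta,f_\delta)_{0\le\delta<\delta_0}$ of the EV system with the following properties.*

1. *The curve starts at $(g_K,0)$ and is continuous in $C^\infty_{\rm loc}(\mathscr B)\times L^1(\Gamma)$. As $\delta\to0$, we have $h_\delta\to0$ uniformly and*
$$\|\delta^{-1}f_\delta-F\|_{L^1(\Gamma)}\to0 .$$
2. *The function $f_\delta\ge0$ is Lipschitz with compact support in $\Gamma$.*
3. *The metric $g_\delta$ is asymptotically flat and $C^\infty$, including on the axis. It extends smoothly to a Killing horizon of Komar angular momentum $aM$. This horizon is bifurcate if $|a|<M$. It is degenerate, with area $8\pi M^2$, if $|a|=M$.*

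The profiles of the next theorem (Definition 2) include all smooth profiles of the type used in [15].

**Theorem 2.** *Let $|a|\le M$ and let $\Phi$ be a two-integral profile. For small $\delta\ge0$ there are solutions with $g_0=g_K$ and $f_\delta=\Phi(\xi,E,L;\delta)$, where $E$ is the energy for $g_\delta$. They satisfy property 3 and are smooth jointly in $\delta$ and the points of $\Gamma$.*

The conclusion of Theorem 2 does not extend to all smooth clouds.

**Theorem 3.** *For every $|a|\le M$ there is a cloud $F\in C_c^\infty(\Gamma)$ for which no family of solutions $(g_\delta,f_\delta)$ has both of the following properties:*

- *$g_\delta$ is smooth, of the form (3.1), and $\delta^{-1}(g_\delta-g_K)$ converges in $C^1_{\rm loc}(\mathscr B)$;*
- *the $f_\delta$ are supported in a fixed compact set and $\delta^{-1}f_\delta\to F$ in the Lipschitz norm.*

*Remark 1.* Theorem 1 has no support condition on $F$. In particular, it covers bound orbits which no barrier of the effective potential separates from the horizon. Such orbits are excluded in [15].

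*Remark 2.* The results are perturbative. We do not claim that the regularity of $f_\delta$ or the mode of convergence in Theorem 1 is optimal.

## 2 Key ideas of the proof

**A substitute for the Carter constant.** Invariant tori with Diophantine rotation number survive a perturbation of the metric. We let $f$ vary across a Cantor family of them and keep it constant in the gaps. Staircase profiles of this kind go back to Grad [10] in plasma physics. See [16], and [4, 9] for stepped-pressure equilibria obtained by KAM theory.

The tori lose slightly more than two derivatives with respect to the metric, and the field equations regain only two. Velocity averaging [8] supplies a further quarter of a derivative, which closes the fixed point argument.

**The degenerate horizon.** We use the harmonic map form of the equations [21]. The auxiliary one-form and the lifts to higher dimensions are taken from Chodosh and Shlapentokh-Rothman [6], on whom [15] also relies.

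Han, Khuri, Weinstein and Xiong [12] proved convergence to a tangent map at a degenerate horizon. The linearised exponents there are integers [13], so the nonlinear terms could produce logarithms; see [22] and its references for such resonances and for their absence in an axisymmetric sector. We exclude them by counting degrees in $\cos\theta$.

**Overview.** Section 4 approximates a cloud by elementary ones, and Section 5 reduces the field equations. Section 6 continues elementary clouds to nearby metrics. Section 7 solves the field equations with a given source. Section 8 proves the theorems.

## 3 Preliminaries and basic background material

### 3.1 Metric ansatz and extendibility

Reversing $\phi$ if necessary, assume $0\le a\le M$. Put
$$\beta=\sqrt{M^2-a^2},\quad r_+=M+\beta,\quad x=r-M,\quad \Delta=x^2-\beta^2,\quad y=\cos\theta,\quad s=\sin^2\theta .$$
Write $x=\beta\cosh u$ with $u>0$ if $\beta>0$, and $x=e^u$ with $u\in\mathbb R$ if $\beta=0$. Let $\mathscr B$ be the set of points $\xi=(u,\theta)$ with $0<\theta<\pi$. We consider metrics
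$$g=-N^2dt^2+X(d\phi-\omega\,dt)^2+e^{2\lambda}(du^2+d\theta^2),\qquad N^2=\Delta e^{2\nu},\quad X=se^{2\psi},\tag{3.1}$$
whose coefficients depend on $\xi$ and are even in $y$. With $\Sigma=r^2+a^2y^2$ and $\Pi=\Delta\Sigma+2Mr(r^2+a^2)$, Kerr is given by
$$e^{2\lambda_K}=\Sigma,\qquad e^{2\psi_K}=e^{-2\nu_K}=\Pi/\Sigma,\qquad \omega_K=2Mar/\Pi .$$
We set $h=(\psi-\psi_K,\nu-\nu_K,\lambda-\lambda_K,\omega-\omega_K)$.

**Definition 1.** The metric (3.1) is *regular* if:

1. $\psi,\nu,\lambda,\omega$ are smooth functions of $(x,y)\in[\beta,\infty)\times[-1,1]$;
2. $\lambda=\psi$ for $y=\pm1$;
3. $\partial_y(\lambda-\nu)$ and $\partial_y\omega$ are smooth multiples of $\Delta$;
4. as $x\to\infty$, the first three components of $h$ are $O(x^{-1})$ and $\omega=O(x^{-3})$, with all $(u,\theta)$-derivatives.

Conditions 1 and 2 make $g$ smooth on the axis, and condition 4 gives asymptotic flatness. For the horizon, let $A(x)$ and $\bar\omega(x)$ be the values of $e^{\lambda-\nu}$ and $\omega$ at $y=1$. Put $dt^*=dt+A\,dx/\Delta$ and $d\phi^*=d\phi+\bar\omega A\,dx/\Delta$. Then
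$$g=-\Delta e^{2\nu}dt^{*2}+2Ae^{2\nu}dt^*dx+\frac{e^{2\lambda}-A^2e^{2\nu}}{\Delta}dx^2+X\Big(d\phi^*-\omega\,dt^*+A\frac{\omega-\bar\omega}{\Delta}dx\Big)^2+e^{2\lambda}d\theta^2 .$$
By condition 3 this is smooth up to $x=\beta$, which is a Killing horizon of surface gravity $\kappa=\beta/A(\beta)$. If $\beta>0$, the coordinates $\sqrt{x-\beta}\,e^{\pm\kappa t}$ and $\phi-\bar\omega(\beta)t$ extend $g$ smoothly over a bifurcation sphere.

### 3.2 The Vlasov field

We use the canonical momenta $p=(p_u,p_\theta)$ and $L=p_\phi$. The reduced phase space $\Gamma=\mathscr B\times\mathbb R^2\times\mathbb R$, with Lebesgue measure, is then independent of the metric. The energy is
$$E=H_g=\omega L+N\big(1+L^2/X+e^{-2\lambda}|p|^2\big)^{1/2},$$
and the Vlasov equation is $\{H_g,f\}=0$. Thus a cloud is a nonnegative element of $L^1(\Gamma)$ invariant under the flow of $H_K$. With $\sigma=N\sqrt X$,
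$$T_{ab}=\int p_ap_b\,f\,\frac{dp\,dL}{\sigma e^{2\lambda}p^t}.$$
This tensor is divergence free if $f$ is a compactly supported Lipschitz solution. If $f$ is even in $p$, it is block diagonal with respect to $(t,\phi)$ and $(u,\theta)$.

**Definition 2.** A *two-integral profile* is a smooth, compactly supported function $\Phi(\xi,E,L;\delta)\ge0$ on $\mathscr B\times\mathbb R^2\times[0,1]$ which is even in $y$, vanishes for $\delta=0$, and is such that the support of $\partial_\xi\Phi$ does not meet the allowed set $\{E\ge H_K(\xi,0,L)\}$.

The dependence on $\xi$ only selects a component of the allowed region, like the cut-off in [15]. By compactness, $\Phi(\xi,H_g,L;\delta)$ solves the Vlasov equation whenever $h$ is small.

Below, $\|\cdot\|_k$ is the norm of $H^k(\mathbb R^2)$, with $k$ real.

## 4 Timelike future directed geodesics in Kerr spacetime

In Mino time, Carter's equations [5] read $\dot r^2=\Delta p_u^2=R(r)$ and $\dot\theta^2=p_\theta^2=\Theta(\theta)$, where
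$$R=\Upsilon^2-\Delta\big(r^2+(L-aE)^2+Q\big),\qquad \Theta=Q-y^2\big(a^2(1-E^2)+L^2/s\big).$$
Here $\Upsilon=E(r^2+a^2)-aL$, which is positive along future directed orbits. Note that $R(r_+)\ge0$. The mass shell relation for (3.1) is $|p|^2=U_h$, where
$$U_h=e^{2\lambda}\big(N^{-2}(E-\omega L)^2-1-L^2/X\big),\qquad U_0=R/\Delta+\Theta .\tag{4.1}$$

Consider the condition
$$E^2<1,\quad R=(1-E^2)(r_2-r)(r-r_1)(r-r_3)(r-r_4),\quad \max(r_+,r_4)\le r_3<r_1\le r_2 .\tag{4.2}$$
Let $\mathcal P$ be the open set of $(E,L,Q)$ satisfying (4.2) with $r_1<r_2$, $\Upsilon(r_1)>0$, $Q>0$ and $L\ne0$. Each of its points labels an invariant torus in $\Gamma$ over a rectangle $[r_1,r_2]\times[\theta_0,\pi-\theta_0]$. The two Mino periods are
$$\Lambda_r=\int_0^{2\pi}\frac{d\chi}{\sqrt{(1-E^2)(r-r_3)(r-r_4)}},\qquad \Lambda_\theta=\int_0^{2\pi}\frac{d\chi}{\sqrt{c_+-c_-\cos^2\chi}} .$$
In the first integral $r=r_1+(r_2-r_1)\sin^2(\chi/2)$. In the second, $c_-<c_+$ are the roots of $c^2-(Q+e+L^2)c+eQ$, with $e=a^2(1-E^2)$. The rotation number $\alpha=\Lambda_r/\Lambda_\theta$ is analytic on $\mathcal P$.

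**Proposition 1.** *On an open subset $\mathcal P_*\subset\mathcal P$ of full measure,*
$$\partial_Q\alpha\neq0,\qquad d\alpha\wedge dr_i\wedge d\theta_0\ne0\quad(i=1,2).$$

*Proof.* The forms $dr_i$ and $d\theta_0$ are nonzero multiples of the differentials in $(E,L,Q)$ of $R$ and $\Theta$ at the turning points. They are independent, because $\partial_EU_0>0$, $\partial_QU_0=0$ and $\partial_Q\Theta=1$. By analyticity, it therefore suffices to show that $\alpha$ is nonconstant along two analytic paths through each point of $\mathcal P$.

*First path.* Fix $(E,L)$ and decrease $Q$, allowing negative values. Since $\partial_QR=-\Delta$, condition (4.2) persists until $r_1$ and $r_3$ merge. This happens at a finite value of $Q$.

*Second path.* Fix the corner $\xi_*$ with coordinates $(r_i,\theta_0)$. Move $L$ towards $0$, and take the constants of the orbit through $(\xi_*,0,L)$. The function $H_K(\xi_*,0,L)$ is convex in $L$ and equals $N_K<1$ at $L=0$. Hence $E$ stays below a constant less than $1$.

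While (4.2) holds, $Q\ge0$, and $R'(r_1)\ge0$ forces $E>0$. The roots therefore stay bounded. One of $r_1,r_2$ is the fixed radius, and the other is a simple root of the remaining cubic. So (4.2) is an open condition along the path, and $\Lambda_r$ is analytic in $L$, even where $r_1=r_2$.

At $L=0$ we have $R=\Delta\Sigma(E^2N_K^{-2}-1)$, evaluated at $\theta_0$. The function
$$N_K^{-2}=1+2M\,\frac r\Sigma\,\frac{r^2+a^2}{\Delta}$$
has negative $r$-derivative for $r>r_+$. Thus $R$ has a single simple zero there, and (4.2) fails. This path too must end with $r_1=r_3$.

At the end of either path, $\Lambda_r\to\infty$ by Fatou's lemma, while $\Lambda_\theta$ remains analytic and bounded. For $a\neq0$ the latter holds because $c_+>\max(c_-,0)$ up to and including the end point. For $a=0$ we have $c_-=0$ and $c_+=Q+L^2$. This cannot reach $0$, since $R$ would then be $r^3(2M-(1-E^2)r)$, with only one positive zero. Hence $\alpha\to\infty$. ∎

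Write $\mu=(E,L)$. Near a point of $\mathcal P_*$ we use $(\mu,\alpha)$ as coordinates on a box $\mathbb D\times\mathcal J$, the product of a closed disc and a closed interval. The box is taken as small as Section 6 requires. For $\gamma>0$ let
$$\mathcal C=\{\alpha\in\mathcal J:\ |k_1+\alpha k_2|\ge\gamma|k|^{-1.1}\ \text{ for all }k\in\mathbb Z^2\setminus0\}.$$

**Definition 3.** An *elementary cloud* equals $\Phi(\mu)\zeta(\alpha)$ on the tori of such a box and vanishes elsewhere. Here $\Phi\ge0$ is smooth, $\zeta\ge0$ is Lipschitz, both are supported in the interior of their domains, and $\zeta'=0$ almost everywhere outside $\mathcal C$, for some $\gamma$.

**Lemma 1.** *Every cloud is an $L^1$ limit of finite sums of elementary clouds.*

*Proof.* The flow of $H_K$ is complete for $L\ne0$, since $t$ is a Cauchy time function. By Poincaré's theorem, almost every point where $F>0$ is recurrent. Discard the null set where $L=0$, $Q=0$, $E^2=1$, or $R$ has a multiple zero in $r>r_+$.

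On the remaining recurrent orbits, $r$ oscillates between two simple zeros $r_1<r_2$, and there is a third zero in $[r_+,r_1)$. If $E^2>1$ there would be a fourth beyond $r_2$, although the sum of the zeros is $-2M/(E^2-1)<0$. So the constants belong to $\mathcal P$.

By Proposition 1, $\alpha$ is irrational almost everywhere, and then the flow on the torus is ergodic. Thus $F$ is a function on $\mathcal P$ (compare [19]). It is a limit of sums of smooth nonnegative products $\Phi(\mu)\zeta_0(\alpha)$ supported in small boxes in $\mathcal P_*$. Finally, replace $\zeta_0$ by
$$\zeta(\alpha)=\zeta_0\big(\min\mathcal J+|\mathcal C\cap(-\infty,\alpha]|\big).$$
This converges uniformly to $\zeta_0$ as $\gamma\to0$, because $|\mathcal J\setminus\mathcal C|\to0$. ∎

## 5 Reduced Einstein–Vlasov system

Let $\rho=\sqrt\Delta\sin\theta$ and $z=xy$ be the Weyl coordinates of Kerr, and write $\sigma=\rho b$. Products of one-forms are Euclidean in $(u,\theta)$. We set
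$$\Delta_0=\partial_u^2+\partial_\theta^2,\qquad \operatorname{div}A=\rho^{-1}\partial_i(\rho A_i),\qquad \mathcal D=\operatorname{div}d=\partial_x\Delta\partial_x+\partial_ys\,\partial_y ,$$
so that $dA\cdot dB=\Delta A_xB_x+sA_yB_y$. The twist form is $\vartheta=\sigma^{-1}X^2(\omega_u\,d\theta-\omega_\theta\,du)$.

Let $G$ be the $(t,\phi)$ block of $g$, and $\nabla$ the connection of $e^{2\lambda}(du^2+d\theta^2)$. The Ricci tensor is block diagonal, with
$$R^A{}_B=-\frac1{2\sigma}\nabla^i(\sigma G^{-1}\nabla_iG)^A{}_B,\qquad R_{ij}=-\delta_{ij}\Delta_0\lambda-\frac{\nabla_i\nabla_jN}{N}-\frac{\nabla_i\nabla_j\sqrt X}{\sqrt X}+\frac{X\omega_i\omega_j}{2N^2}.$$
Let $T$ be block diagonal and put $\mathcal R=8\pi(T-\frac12g\operatorname{tr}T)$. The equations for $R^A{}_B$ and for $R_{uu}+R_{\theta\theta}$ become
$$\Delta_0\sigma=S_1,\tag{5.1}$$
$$d\vartheta=S_2\,du\wedge d\theta,\qquad \operatorname{div}(bX^{-2}\vartheta)=0,\tag{5.2}$$
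$$b^{-1}\operatorname{div}(b\,d\log X)+X^{-2}|\vartheta|^2=S_3,\tag{5.3}$$
$$-2\Delta_0\lambda-N^{-1}\Delta_0N-X^{-1/2}\Delta_0\sqrt X+\tfrac12X^{-2}|\vartheta|^2=S_4,\tag{5.4}$$
where
$$S=\big(-\sigma e^{2\lambda}\mathcal R^A{}_A,\ -2\sigma e^{2\lambda}\mathcal R^t{}_\phi,\ -2e^{2\lambda}X^{-1}\mathcal R_{\phi\phi},\ \mathcal R_{uu}+\mathcal R_{\theta\theta}\big).\tag{5.5}$$
The second equation in (5.2) is the condition for recovering $\omega$ from $\vartheta$. In terms of $h$, the system has the form
$$\Delta_0h=\mathcal N(\xi,h,\nabla h)+\mathcal N'(\xi,h)S\tag{5.6}$$
on $\mathscr B$, with analytic $\mathcal N$ and $\mathcal N'$. For Vlasov matter,
$$S(\xi)=\int\mathsf w(\xi,p,L,h(\xi))\,f\,dp\,dL\tag{5.7}$$
with a smooth weight $\mathsf w$.

Put $w=u+i\theta$. The remaining Einstein equation is $\Xi:=\sigma(R_{ww}-\mathcal R_{ww})=0$, where
$$\begin{aligned}\sigma R_{ww}&=2\lambda_w\sigma_w-\sqrt X\,N_{ww}-N(\sqrt X)_{ww}-\tfrac12\sigma X^{-2}\vartheta_w^2\\&=2(\lambda+\tfrac12\log X)_w\,\sigma_w-\sigma_{ww}-\tfrac12\sigma X^{-2}(X_w^2+\vartheta_w^2).\end{aligned}\tag{5.8}$$

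## 6 Perturbation of trapped Kerr geodesics

We use Hamilton's notion of a smooth tame map. Products, compositions and inverses of diffeomorphisms are smooth tame [11, II.2], and hence so are pointwise implicit functions. We need his implicit function theorem with quadratic error.

**Theorem A** ([11, III.3.3.1]). *Let $A(h,\varrho)$ be a smooth tame map between tame Fréchet spaces with $A(0,0)=0$. Suppose that near $(0,0)$ there are smooth tame maps $\mathcal V(h,\varrho)e$, linear in $e$, and $\mathcal Q(h,\varrho)\{\cdot,\cdot\}$, bilinear, such that $D_\varrho A\,\mathcal Ve=e+\mathcal Q\{A,e\}$. Then $A=0$ has a smooth tame solution $\varrho(h)$ near $h=0$, with $\varrho(0)=0$.*

We also need an averaging lemma of DiPerna and Lions [8].

**Lemma 2.** *Let $v,g_0,g_1\in L^2(\mathbb R^2_\xi\times\mathbb R^2_p)$ be supported in a fixed bounded set of $p$, with $p\cdot\nabla_\xi v=g_0+\nabla_p\cdot g_1$. Then $\|\int v\,dp\|_{1/4}\le C\|(v,g_0,g_1)\|_{L^2}$.*

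*Proof.* Take the Fourier transform in $\xi$. For frequencies $|k|\ge1$, split the $p$-integral with a cut-off $\chi(p\cdot k/|k|^{1/2})$. The strip has measure $O(|k|^{-1/2})$, and Cauchy–Schwarz applies there. Outside the strip, use the equation and integrate by parts. The multiplier $(1-\chi)/(p\cdot k)$ has norm $O(|k|^{-1/4})$ in $H^1_{\rm loc}(dp)$. ∎

**Proposition 2.** *Let $F$ be an elementary cloud. There are a compact rectangle $\Omega\subset\mathscr B$ and numbers $l,d,\varepsilon>0$ with the following property. To each $h\in H^\infty$ which is even in $y$ and has $\|h\|_l<\varepsilon$, there corresponds a Lipschitz solution $f[h]\ge0$ of the Vlasov equation, with $f[0]=F$. It depends only on $h|_\Omega$, is supported in a fixed compact set over $\Omega$, and is invariant under $p\mapsto-p$ and the equatorial reflection. Its energy-momentum tensor is smooth. The source $P(h)$ given by (5.7) depends smoothly on $h$, and*
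$$\|DP(h)\dot h\|_n\le C_n\big(\|\dot h\|_{n+d}+\|h\|_{n+d}\|\dot h\|_d\big)\quad(n\in\mathbb N),\tag{6.1}$$
$$\|f[h]-f[h']\|_{L^2}+\|P(h)-P(h')\|_{1/4}\le C\|h-h'\|_{2.1}.\tag{6.2}$$

*Proof.* **Step 1: reduction.** For fixed $\mu$, the geodesics are the orbits of the Hamiltonian $|p|^2-U_h$ on its zero level. For $h=0$ this Hamiltonian is a sum of two oscillators, by (4.1). Let $(\varphi_1,I_1)$ and $(\varphi_2,I)$ be their action-angle variables, which are analytic in $\mu$.

Near the central torus of the box, the zero level is a graph $I_1=-\mathcal K(\varphi,I,\mu)$. With $\varphi_1$ as time, the motion has Hamiltonian $\mathcal K$. The variables $(\varphi,I,\mu)$ form a chart $\Psi_h$ of $\Gamma$. The inverse chart is obtained by putting $E=H_g$ and evaluating the fixed action-angle functions. Both $\mathcal K$ and $\Psi_h$ are smooth tame in $h$.

For $h=0$ we have $\mathcal K=\mathcal K_0(I,\mu)$ and $\partial_I\mathcal K_0=\alpha$. Proposition 1 gives $\partial_I^2\mathcal K_0\ne0$. We assume that $\alpha$ increases with $I$; the other case is symmetric.

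For $h=0$ and fixed $\alpha$, the projection $(\varphi,\mu)\mapsto\xi$ is a submersion. Indeed, $\partial_{\varphi_1}r\neq0$ and $\partial_{\varphi_2}\theta\ne0$ except at turning points. There the missing directions come from varying $\mu$, because $dr_i\wedge d\theta_0\neq0$ on the level sets of $\alpha$. We take the range of $I$, and then the box, so small that all projections below are uniformly close to this one.

**Step 2: the tori.** Let $\mathcal L(\varphi,v,\mu)$ be the Legendre transform of $\mathcal K$ in $I$, and let $D=\partial_{\varphi_1}+\alpha\partial_\eta$. Following the Lagrangian approach of [20], we look for $W=\eta+\varrho(\varphi_1,\eta,\mu,\alpha)$ solving
$$\mathcal E:=D[\mathcal L_v]-\mathcal L_{\varphi_2}=0,$$
where the derivatives of $\mathcal L$ are evaluated at $(\varphi_1,W,DW,\mu)$.

We take $\varrho$ in $\mathcal F=C^\infty(\mathbb T^2\times\mathbb D;\operatorname{Lip}\mathcal C)$. This space is tame, since the usual proof by extension and Fourier series allows values in a Banach space. As $\operatorname{Lip}\mathcal C$ is a Banach algebra on which smooth functions act, $A=W_\eta\mathcal E$ is smooth tame. Integration by parts gives $\int_{\mathbb T^2}A=-\int_{\mathbb T^2}\partial_\eta[\mathcal L]=0$. So $A$ takes values in the mean zero subspace $\mathcal F_0$. On $\mathcal F_0$ the operator $D^{-1}$ is tame, because $\|(k_1+\alpha k_2)^{-1}\|_{\operatorname{Lip}\mathcal C}\le C|k|^{3.2}$.

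The identity $D_\varrho\mathcal E\cdot W_\eta=\partial_\eta\mathcal E$ gives
$$D_\varrho A\cdot(W_\eta\, q)=D(\mathcal L_{vv}W_\eta^2\,Dq)+\partial_\eta(qA).$$
For $e\in\mathcal F_0$ put
$$q=D^{-1}\big[(D^{-1}e+c)/(\mathcal L_{vv}W_\eta^2)\big],$$
where $c(\mu,\alpha)$ is chosen so that the bracket has mean zero. Theorem A applies with $\mathcal Ve=W_\eta q$.

We obtain invariant graphs $I=V_\alpha(\varphi,\mu)$, defined by $V_\alpha(\varphi_1,W,\mu)=\mathcal L_v$. The map $h\mapsto V\in\mathcal F$ is smooth tame. For large $l$ and small $\varepsilon$, the function $V$ is close to its Kerr value in $C^4(\mathbb T^2\times\mathbb D;\operatorname{Lip}\mathcal C)$. In particular, for some $c_0>0$,
$$V_\alpha-V_{\alpha'}\ge c_0(\alpha-\alpha')\qquad(\alpha>\alpha'\text{ in }\mathcal C).\tag{6.3}$$

**Step 3: the distribution function.** Define
$$Z_h=\Phi(\mu)\int_{\mathcal C}\zeta'(\alpha)\,\mathbf 1\{I>V_\alpha(\varphi,\mu)\}\,d\alpha,\qquad f[h]=Z_h\circ\Psi_h^{-1}.$$
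By (6.3), the integral equals $\zeta(\sup\{\alpha\in\mathcal C:V_\alpha<I\})$ between the extreme tori and vanishes outside them. So $f[h]\ge0$, it extends by zero, and $f[0]=F$. It is invariant because the graphs are.

It is also uniformly Lipschitz. By (6.3), moving the point a distance $\epsilon$ changes the indicator only for a set of $\alpha$ of measure $O(\epsilon)$. Averaging over the two reflections gives the stated symmetries and affects none of the estimates.

**Step 4: proof of (6.1).** Every moment of $f[h]$ is the push-forward to $\mathscr B$ of $Z_h$ times a smooth density, which we cut off in $I$. Substitute $I=V_\alpha+\iota$. The moment becomes
$$\int_{\mathcal C}\zeta'(\alpha)\int_0^{\iota_0}(\pi_{\alpha,\iota})_*\,m_{\alpha,\iota}\;d\iota\,d\alpha .$$
Here $\pi_{\alpha,\iota}:\mathbb T^2\times\mathbb D\to\mathscr B$ is a submersion by Step 1, and $m_{\alpha,\iota}$ is a smooth density supported in the interior. Both are smooth tame in $h$, uniformly in $(\alpha,\iota)$.

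After a partition of unity, push-forward by a submersion consists of inverting a local diffeomorphism, composing, and integrating in two variables. It is therefore smooth tame, with uniform constants by compactness of the range of $(\alpha,\iota)$. This proves that all moments are smooth, and it gives (6.1).

**Step 5: proof of (6.2).** Let a dot denote the variation in a direction $\dot h$. Invariance of $V=V_\alpha$ means $\partial_{\varphi_1}V+\partial_{\varphi_2}[\mathcal K(\varphi,V,\mu)]=0$. Put $q=W_\eta\,\dot V(\varphi_1,W,\mu)$. Linearising this equation and the relation $DW=\mathcal K_I$, we find
$$Dq=-\partial_\eta[\dot{\mathcal K}],\qquad D(\dot W/W_\eta)=W_\eta^{-2}\mathcal K_{II}\,q+W_\eta^{-1}\dot{\mathcal K}_I ,$$
with all terms evaluated on the torus.

The first identity bounds the mean zero part of $q$ in $L^2(\mathbb T^2)$ by $C\|\dot{\mathcal K}\|_{H^{2.1}(\mathbb T^2)}$. The integral of the second identity then bounds the mean of $q$, since $\mathcal K_{II}$ has a sign.

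Now $\dot{\mathcal K}$ is linear in $\dot h(\xi)$, and $\dot{\mathcal K}_I$ is linear in $(\dot h,\nabla\dot h)(\xi)$. Pull-back by a submersion is bounded on $H^{k}$ for $k\ge0$. Hence $\|\dot V_\alpha\|_{L^2(\mathbb T^2\times\mathbb D)}\le C\|\dot h\|_{2.1}$. Integrating along the segment from $h$ to $h'$ gives
$$\|V_\alpha-V'_\alpha\|_{L^2(\mathbb T^2\times\mathbb D)}\le C\|h-h'\|_{2.1}.$$

Fix $(\varphi,\mu)$. Let $d_\alpha=|V_\alpha-V_\alpha'|$, and let $\mathcal C_I$ be the set of $\alpha$ for which $I$ lies between $V_\alpha$ and $V'_\alpha$. Then $|Z_h-Z_{h'}|\le C|\mathcal C_I|$. If $\alpha,\alpha'\in\mathcal C_I$ and $d_{\alpha'}\le d_\alpha$, then $|\alpha-\alpha'|\le 2d_\alpha/c_0$ by (6.3). Therefore
$$\int|\mathcal C_I|^2\,dI\le C\int\!\!\int_{\mathcal C_I}d_\alpha\,d\alpha\,dI=C\int_{\mathcal C}d_\alpha^2\,d\alpha .$$
Also $|\Psi_h^{-1}-\Psi_{h'}^{-1}|\le C|h-h'|$ pointwise, and $Z_h$ is Lipschitz. This proves the bound for $f-f'=f[h]-f[h']$.

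Finally, $\{H_g,f-f'\}=\{H_{g'}-H_g,f'\}$ has $L^2$ norm at most $C\|h-h'\|_1$. The vector $\partial_pH_g$ is a positive smooth multiple of $p$. So for each $L$, Lemma 2 applies to $v=\mathsf w\cdot(f-f')$, with the force term written in divergence form. We integrate the resulting bound in $L$. The change of the weight $\mathsf w$ contributes at most $C\|h-h'\|_1$ in $H^1$. ∎

**Lemma 3.** *For every sufficiently large $k_0\ge l$, the map $P$ extends to the ball $\|h\|_{k_0}\le\varepsilon/2$ of even functions, and there*
$$\|P(h)-P(h')\|_2\le C\|h-h'\|_4,\qquad \|P(h)\|_{k-1.95}\le C_k(1+\|h\|_k)\quad(k\ge k_0).$$

*Proof.* Suppose that $\dot h$ has frequencies at most $\Lambda$, where $\Lambda\ge1$, and that $\|h\|_{n+d}\le C_n\Lambda^n$. By (6.2) and (6.1),
$$\|DP(h)\dot h\|_{1/4}\le C\Lambda^{2.1}\|\dot h\|_0,\qquad \|DP(h)\dot h\|_n\le C_n\Lambda^{n+d}\|\dot h\|_0 .$$
Interpolate at $m=(1-t)/4+tn$. The resulting exponent is $m+1.85(1-t)+td$. Hence, for $n=n(m)$ large,
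$$\|DP(h)\dot h\|_m\le C_m\Lambda^{m+1.9}\|\dot h\|_0 .\tag{6.4}$$

Take $k_0\ge\max(4,n(2)+d)$. Summing (6.4) with $m=2$ over the dyadic pieces of $h-h'$ gives the first bound for smooth functions, and thus the extension.

For the second bound, let $h_j$ be the truncation of $h$ at frequency $2^j$. Then $\|h_j\|_{n+d}\le C_n2^{jn}$. So (6.4), with $m=k-1.95$, gives
$$\|P(h_{j+1})-P(h_j)\|_{m}\le C_k2^{-j/20}\|h\|_k,$$
which is summable. ∎

## 7 Solving for the renormalised quantities

Let $\Omega\subset\mathscr B$ be a compact rectangle, symmetric about the equator. Let $H^k_\Omega$ be the space of $H^k$ sources which are supported in $\Omega$ and even in $y$.

**Proposition 3.** *There are a ball $\mathcal U\subset H^2_\Omega$ about $0$ and a map $S\mapsto h=\mathcal S(S)$ on $\mathcal U$ which solves (5.1)–(5.4), satisfies $\mathcal S(0)=0$, and has the following properties.*

(a) *For $k\ge2$, the map $\mathcal S:\mathcal U\cap H^k\to H^{k+2}_{\rm loc}(\mathscr B)$ is smooth and bounded on bounded sets. Its values near $0$ do not change when $\Omega$ is enlarged.*

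(b) *Suppose that $S$ is given by (5.5) for the resulting metric $g$ and a smooth, block diagonal, divergence free tensor $T$ supported over $\Omega$. Then $g$ solves the Einstein equations and is regular, and $\sup|h|\le C\|S\|_2$. The horizon has angular momentum $aM$, and area $8\pi M^2$ if $\beta=0$.*

The proof occupies the rest of this section.

### 7.1 Renormalised unknowns

Equation (5.1) reads
$$\rho\,(x^2-\beta^2y^2)\,(\partial_\rho^2+2\rho^{-1}\partial_\rho+\partial_z^2)\,b=S_1.$$
We take $b-1$ to be the Newtonian potential in $\mathbb R^4$. It is $O(x^{-2})$ at infinity, even in $z$, and analytic in $(\rho^2,z)$ near $\rho=0$.

Next we choose a one-form $B$, linear in $S_2$ and odd under the reflection, with $dB=S_2\,du\wedge d\theta$. We take
$$B=c\,\chi_1(x)\,d\chi_2(y)+B_1 .$$
Here $\chi_1$ and $\chi_2$ are smooth step functions which vary only within the ranges of $\Omega$, with $\chi_1=0$ near the horizon and $\chi_2$ odd. The constant $c$ accounts for $\int S_2$. The form $B_1\in H^3$ has compact support in $\mathscr B$ and is given by Bogovskiĭ's operator [7].

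The Kerr twist potential is $Y_K=2May(3-y^2)+2Ma^3ys^2/\Sigma$. We set
$$X=X_Ke^{v_1},\qquad Y=Y_K+sX_Kv_2,\qquad \vartheta=dY+B,\tag{7.1}$$
with $v_1$ even and $v_2$ odd in $y$.

Extend functions to the cylinder $\mathbb R_u\times\mathbb T_\theta$, evenly in $\theta$, and evenly in $u$ if $\beta>0$. Let $\mathcal X^k$ be the space of such functions with norm $\|x^{-3/4}(1+x)\,v\|_{C^{k,1/2}}$. The operator $\partial_y=-(\sin\theta)^{-1}\partial_\theta$ maps $\mathcal X^2$ to $\mathcal X^0$. Put
$$\mathcal D'=\partial_x\Delta\partial_x+s\partial_y^2-6y\partial_y-6 .$$
Then $\mathcal D$ and $\mathcal D'+6$ are the Laplacians of $\mathbb H^2\times S^2$ and $\mathbb H^2\times S^6$ acting on symmetric functions. So Schauder estimates hold for both operators, uniformly on the cylinder.

We have the identities
$$\mathcal D\log s=-2,\quad dA\cdot d\log s=-2yA_y,\quad \operatorname{div}\big(s^{-2}d(s^2A)\big)=(\mathcal D'+2)A,\quad (\mathcal D-4/s)(sA)=s\mathcal D'A .$$
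Moreover $\partial_xY_K$ is divisible by $s^2$, and $\partial_yY_K$ by $s$. Multiply the second equation of (5.2) by $X^2/(bsX_K)$. Together with (5.3), it takes the triangular form
$$\mathcal Dv_1=\mathcal N_1+S_3,\qquad \mathcal D'v_2=\mathcal N_2+\mathcal N_3\,\partial_yv_1 .\tag{7.2}$$
The $\mathcal N_i$ are smooth functions of $v$, $\nabla v$, $\nabla\log b$, $\partial_y\log b$, $B$ and $\operatorname{div}B$, with uniform bounds on the cylinder. The functions $\mathcal N_1,\mathcal N_2$ vanish when these arguments do. Hence (7.2) defines a smooth map from a neighbourhood of $0$ in $(\mathcal X^2)^2\times H^2_\Omega$ to $(\mathcal X^0)^2$, and it preserves the parities. Let $\mathbf L$ be its derivative in $v$ at $0$.

### 7.2 Coordinates adapted to the extremal horizon

Let $\beta=0$ and let $x$ be small, so that $S=B=0$. At $x=0$ the Kerr map $(X_K,Y_K)$ traces the geodesic $X^2+Y^2=j^2$, with $j=4M^2$, of the hyperbolic metric $X^{-2}(dX^2+dY^2)$. Fermi coordinates about this geodesic are
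$$\sinh n=\frac{X^2+Y^2-j^2}{2jX},\qquad \tau=\frac12\log\frac{X^2+(Y+j)^2}{X^2+(Y-j)^2}.$$
In these coordinates the hyperbolic metric is $dn^2+\cosh^2\!n\,d\tau^2$. Write
$$\tau=\tau_0+m_1,\qquad n=sm_2,\qquad \tau_0=\log\frac{1+y}{1-y}.$$

Since $Y=\pm j+O(s^2)$ at $y=\pm1$, the pair $m=(m_1,m_2)$ is a smooth function of $(x,y,v)$. It vanishes for $x=0$, $v=0$. Comparing area forms gives $|\det\partial_vm|=e^{-v_1}/\cosh n$, so $m$ can replace $v$ as the unknown. The function $m_1$ is odd in $y$.

We have $\mathcal D\tau_0=0$, $d\tau_0\cdot dA=2A_y$ and $|d\tau_0|^2=4/s$. With $c=\log(b\cosh^2n)$, system (7.2) becomes
$$\begin{aligned}\mathcal Dm_1&=-2\partial_yc-dc\cdot dm_1,\\ s\mathcal D'm_2&=-d\log b\cdot dn+\frac4s(\sinh n\cosh n-n)+\sinh n\cosh n\,\big(4\partial_ym_1+|dm_1|^2\big).\end{aligned}\tag{7.3}$$
The second right-hand side is divisible by $s$.

With $x$ as radius, $\mathcal D=x^2\Delta_{\mathbb R^3}$ and $\mathcal D'(x^2\,\cdot)=x^4\Delta_{\mathbb R^7}$. The expansion of solutions of Poisson's equation at an isolated point therefore gives the following statement. If $-1<\gamma<\gamma'$ are not integers, $m=O(x^\gamma)$ and $(\mathcal Dm_1,\mathcal D'm_2)=O(x^{\gamma'})$, then
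$$m=\sum_{\gamma<\ell<\gamma'}x^\ell\big(c_\ell\mathrm P_\ell(y),\,c'_\ell\mathrm P_\ell''(y)\big)+O(x^{\gamma'}).\tag{7.4}$$
Here $\mathrm P_\ell$ are the Legendre polynomials. The bounds are understood in Hölder norms on unit cylinders, with the usual gain of two derivatives.

### 7.3 The linear problem

**Lemma 4.** *For all $\beta\ge0$, the operator $\mathbf L:(\mathcal X^2)^2\to(\mathcal X^0)^2$ is an isomorphism on pairs with the above parities.*

*Proof.* In the orthonormal frame $(X\partial_X,X\partial_Y)$, the pair $J=(v_1,sv_2)$ is a variation of the Kerr harmonic map. Its image under the Jacobi operator is $((\mathbf Lv)_1,s(\mathbf Lv)_2)$. The target has negative curvature, so Kato's inequality gives
$$\mathcal D|J|\ge-|\mathbf Lv| .$$
This holds weakly on $\mathbb H^2\times S^2$, because $|J|$ is locally Lipschitz and $\{\rho=0\}$ has codimension two. Injectivity follows from the maximum principle.

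For surjectivity, consider the Dirichlet problem on $|u|\le u_0$. There $\mathbf L$ is an invertible triangular operator plus a compact one. It is injective, hence invertible. Since $\mathcal Dx^{-1/4}\le-\frac3{16}x^{-1/4}$, we have
$$x^{1/4}|J|\le C\|\mathbf Lv\|_{\mathcal X^0}.$$

Apply the Schauder estimates to $v_1$ and then to $v_2$. On unit cylinders, the lower order terms are absorbed using
$$\|v\|_{C^{1,1/2}}\le\epsilon\|v\|_{C^{2,1/2}}+C_\epsilon\|J\|_{C^0}.$$
This bounds $x^{1/4}v$ in $C^{2,1/2}$ independently of $u_0$. Letting $u_0\to\infty$ completes the proof when $\beta>0$.

Let $\beta=0$. For Kerr, $m=O(x)$, and with $b=1$ the right-hand sides of (7.3) are at least quadratic in $m$. So the variation $\dot m=O(x^{-1/4})$ of the solution just found satisfies $(\mathcal D\dot m_1,\mathcal D'\dot m_2)=O(x^{3/4})$. By (7.4), $\dot m=(c_0,0)+O(x^{3/4})$. The constant vanishes because $\dot m_1$ is odd. ∎

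The implicit function theorem now gives a solution $v(S)$ of (7.2). By the Schauder estimates, the weighted bounds hold for all derivatives near the ends of the cylinder. A different choice of $B$ changes it by an exact form which is absorbed in $v_2$. By local uniqueness, $X$ and $\vartheta$ do not depend on this choice for small $S$.

We recover $\omega$, vanishing at infinity, from
$$\omega_x=-b\,e^{-4\psi}\vartheta_y/s,\qquad \omega_y=\Delta\, b\,e^{-4\psi}\vartheta_x/s^2 .\tag{7.5}$$
The quotients are regular on the axis by (7.1). The Komar angular momentum of the horizon is $\frac18\big(Y|_{y=1}-Y|_{y=-1}\big)=aM$.

### 7.4 Solving for $\lambda$

Equation (5.4) prescribes $\Delta_0(\lambda-\lambda_K)\in\mathcal X^0$. On the nonzero Fourier modes in $\theta$ we solve it in $\mathcal X^2$. This is possible because the exponential rates of the weight are less than $1$.

For the zero mode $\ell_0(u)$ we impose $\ell_0'=0$ at the horizon, that is, at $u=0$ or $u=-\infty$. We also require $\ell_0-c_*u\to0$ as $u\to+\infty$, where $c_*=\ell_0'(+\infty)$.

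This defines $h=\mathcal S(S)$, which is smooth in $S$ with values in $C^{2,1/2}_{\rm loc}$. Interior regularity for (5.6) gives (a).

From now on assume the hypothesis of (b). By (5.1)–(5.4), the tensor $\mathrm{Ric}-\mathcal R$ has only trace free $(u,\theta)$ components. It is divergence free by the Bianchi identity, and this says that $\Xi$ is holomorphic in $\mathscr B$.

Continue $\sqrt X$ oddly across the axis, and $N$ oddly across $u=0$ if $\beta>0$. The first line of (5.8) shows that $\Xi$ is then continuous. By reflection, it is entire and $2\pi i$-periodic. Subtracting the Kerr expression, which vanishes, gives
$$\Xi=c_*\rho_w+o(e^u)\qquad(u\to+\infty).$$

If $\beta=0$, we also have $\Xi=o(e^u)$ as $u\to-\infty$. Liouville's theorem applied to $e^{-w}\Xi$ gives $\Xi=0$.

If $\beta>0$, then $\Xi$ is even, so $\Xi=c_0+c_1\cosh w$. It vanishes at $w=0$ and $w=i\pi$, where $N=X=\sigma_w=0$. So again $\Xi=0$.

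Thus all Einstein equations hold, and $c_*=0$. On the axis, $\Xi=0$ reads $\partial_u(\lambda-\psi)=0$. Since $\lambda-\psi\to0$ at infinity, condition 2 of Definition 1 follows. The construction now also gives $\sup|h|\le C\|S\|_2$.

Suppose $\beta>0$. Elliptic regularity makes $v$ and $\lambda$ smooth on the cylinder. Being even, they are smooth in $(x,y)$. On $u=0$, the equation $\Xi=0$ reads $\partial_\theta(\lambda-\nu)=0$. With (7.5), this proves conditions 1 and 3.

### 7.5 Asymptotic flatness

As $x\to\infty$ we have $e^{2\psi_K}=x^2(1+O(x^{-1}))$, and (7.2) gives
$$|\mathcal D'v_2|\le Cx^{-2}+Cx^{-1/4}(|v_2|+|\nabla v_2|),\qquad |\mathcal Dv_1|\le Cx^{-2}+C(|v_2|+|\nabla v_2|)^2 .$$
The corresponding bounds hold for derivatives. The functions $x^{-\gamma}$ with $0<\gamma\le2$ are barriers for $\mathcal D'$. Finitely many applications of the maximum principle and the Schauder estimates give $v_2=O(x^{-2})$. The barrier $x^{-1}-x^{-3/2}$ for $\mathcal D$ then gives $v_1=O(x^{-1})$.

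Now (7.5) yields $\omega=O(x^{-3})$, and $\Xi=0$ yields $(\lambda-\lambda_K)_w=O(x^{-1})$. This is condition 4.

### 7.6 The degenerate horizon

Let $\beta=0$.

**Lemma 5.** *The pair $m$ is smooth in $(x,y)$ up to $x=0$. Moreover $m_1=c_1xy+O(x^2)$ and $m_2=O(x^2)$.*

*Proof.* Let $\mathcal A$ be the ring of formal series $\sum_i x^iq_i(y)$ with $q_i$ a polynomial of degree at most $i$. Let $\mathcal A'$ be the ideal in which $\deg q_i\le i-1$. Then
$$\partial_y\mathcal A\subset\mathcal A',\qquad d\mathcal A\cdot d\mathcal A\subset\mathcal A' .$$
The second inclusion is the null structure. It follows from the cancellation of the top degree in
$$d(xy)^i\cdot d(xy)^k=ik\,x^{i+k}y^{i+k-2}.$$
If $n\in\mathcal A$ is divisible by $s$, then $n/s\in\mathcal A'$. The Taylor series of $\log b$ lies in $\mathcal A$, because $z=xy$ and $\rho^2=x^2s$ do. Consequently, if $m_1$ and $sm_2$ belong to $\mathcal A$ and have no constant term, both right-hand sides of (7.3) belong to $\mathcal A'$.

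On $x^i\mathrm P_\ell$ and $x^i\mathrm P''_\ell$ respectively, $\mathcal D$ and $\mathcal D'$ act as multiplication by $i(i+1)-\ell(\ell+1)$. Elements of $\mathcal A'$ involve only $\mathrm P_\ell$, or $s\mathrm P_\ell''$, with $\ell<i$. So there is no resonance.

We show by induction that $m=m^k+O(x^{k+1/2})$ with all $(u,\theta)$-derivatives, where $m^k_1$ and $sm^k_2$ are polynomials in $\mathcal A$ without constant term. Start with $m^0=0$.

Replacing $m$ by $m^k$ on the right of (7.3) changes $(\mathcal Dm_1,\mathcal D'm_2)$ by $O(x^{k+3/2})$. This uses $d\log b=O(x^2)$, together with $m=O(x^{3/4})$ when $k=0$ and $m=O(x)$ when $k\ge1$. By the absence of resonance, the Taylor terms of order at most $k+1$ are removed by subtracting a polynomial of the required type. Then (7.4) gives the next step, since $x^\ell\mathrm P_\ell$ and $x^\ell s\mathrm P''_\ell$ belong to $\mathcal A$.

These expansions prove smoothness. The right-hand sides are $O(x^2)$, so the term of order $x$ is $(c_1xy,0)$. ∎

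It follows that $\psi$, $\nu$ and, by (7.5), $\omega$ are smooth, and that $\Delta$ divides $\omega_y$.

We have $\sigma=b_0\,x\sin\theta\,(1+O(x^2))$ with a constant $b_0>0$. So $\sigma_w/x$ does not vanish at $x=0$. By the first line of (5.8), $(\lambda-\lambda_K)_w$ is smooth in $(x,\theta)$ and vanishes at $x=0$. Hence $\lambda$ is smooth and $\lambda-\lambda_K$ is constant on the horizon. Since $\psi=\psi_K$ there, condition 2 shows that the constant is zero. The area is therefore that of extremal Kerr.

It remains to treat $\lambda-\nu$. Away from the axis, Lemma 5 gives
$$X^{-2}(X_w^2+Y_w^2)=n_w^2+\cosh^2\!n\,\tau_w^2=\Big(\frac{i}{\sin\theta}+\frac{c_1e^w}{2}\Big)^2+O(x^2).$$
Also $\sigma_{ww}/\sigma_w=1+O(x^2)$ and $\sigma/\sigma_w=2ie^{-i\theta}\sin\theta+O(x^2)$. The second line of (5.8) then yields
$$(\lambda+\tfrac12\log X)_w=-\tfrac i2\cot\theta-\tfrac12c_1x+O(x^2).$$
Now $\lambda-\nu=\lambda+\frac12\log X-\log\sin\theta-\log b$. Taking imaginary parts gives $\partial_\theta(\lambda-\nu)=O(x^2)$. This is condition 3, and Proposition 3 is proved. ∎

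## 8 Proof of the main results

### 8.1 Proof of Theorem 1

Let $F_1,\dots,F_n$ be elementary clouds, with maps $f_j$ and $P_j$ from Proposition 2. Choose $\Omega$, $\varepsilon$ and $k_0$ suitable for all of them. Let $\chi\in C_c^\infty(\mathscr B)$ be even in $y$ and equal to $1$ near $\Omega$. For $c\in[0,\infty)^n$ consider the equation
$$\tilde h=\chi\,\mathcal S\Big(\sum_jc_jP_j(\tilde h)\Big).\tag{8.1}$$

The ball $\|\tilde h\|_{k_0}\le\varepsilon/2$ of even functions is complete in the $H^4$ distance. By Lemma 3 and Proposition 3(a), for small $|c|$ the right-hand side of (8.1) is a contraction of this ball.

The same two results show that a bound for the fixed point in $H^k$, with $k\ge k_0$, gives a bound in $H^{k+0.05}$. So the fixed point is bounded in every $H^k$, uniformly in $c$. By interpolation it is continuous in $c$ in all these spaces.

Let $g$ be the metric given by $\mathcal S(\sum c_jP_j(\tilde h))$, and let $f=\sum c_jf_j[\tilde h]$. Then $f$ solves the Vlasov equation for $g$. By Proposition 3(b), $(g,f)$ solves the EV system and has properties 2 and 3. By (6.2),
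$$\Big\|f-\sum c_jF_j\Big\|_{L^1}=O(|c|^2).$$
By uniqueness of the fixed point, adding further clouds with coefficient zero does not change the solution for small $|c|$.

Now let $F$ be any cloud. By Lemma 1, choose finite sums $F^{(n)}\to F$ of elementary clouds. Apply the construction to the combination $\delta F^{(n)}_t$, where $F^{(n)}_t=(1-t)F^{(n)}+tF^{(n+1)}$ and $t\in[0,1]$. Call the solution $(g,f)^n_{\delta,t}$.

Choose $\delta_n$ strictly decreasing to $0$ such that, for $0<\delta\le\delta_n$ and all $t$, this solution exists and satisfies:

- $\|\delta^{-1}f-F^{(n)}_t\|_{L^1}\le1/n$;
- $h$ is within $1/n$ of $0$, both uniformly and in a fixed metric for $C^\infty_{\rm loc}(\mathscr B)$;
- $(g,f)^n_{\delta,0}=(g,f)^{n-1}_{\delta,1}$ if $n\ge2$.

On $[\delta_{n+1},\delta_n]$ use $(g,f)^n_{\delta,t}$, with $t$ decreasing linearly from $1$ to $0$. The pieces join to a curve with property 1. ∎

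### 8.2 Proof of Theorem 2

For $f=\Phi(\xi,H_g,L;\delta)$, the source (5.7) is a smooth function $P(\xi,h(\xi),\delta)$. It has compact support in $\xi$ and vanishes for $\delta=0$. The implicit function theorem solves $\tilde h=\chi\,\mathcal S(P(\cdot,\tilde h,\delta))$ in $H^4$, smoothly in $\delta$. By Proposition 3(a), the solution is smooth in $\delta$ with values in every $H^k$. Proposition 3(b) completes the proof. ∎

### 8.3 Proof of Theorem 3

The argument uses Poincaré's obstruction at a resonant torus.

Let $z_0=(\xi_0,0,L_0)$ be a circular equatorial orbit of large radius. It is a nondegenerate local minimum of $H_K$ at fixed $L$. Let $E_c(L)$ be the corresponding minimum value for $L$ near $L_0$. Take a small compact invariant neighbourhood $\mathcal O$ of $z_0$. Let $\mathcal W$ be the Fréchet space of smooth real invariant functions supported in $\mathcal O$.

The orbits through $\xi_0$ with small $p_u,p_\theta\ne0$ and $L$ near $L_0$ have constants filling an open subset of $\mathcal P$. Among their tori choose one, $\mathcal T\subset\mathcal O$, with constants in $\mathcal P_*$ and with $\alpha$ rational, of denominator $q$. In the chart of Section 6, write it as $\{I=I_0,\ \mu=\mu_0\}$. For a variation $\dot h$ of Kerr, put
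$$\mathcal M[\dot h](\eta)=\int_0^{2\pi q}\dot{\mathcal K}(\varphi_1,\eta+\alpha\varphi_1,I_0,\mu_0)\,d\varphi_1 .$$
Here $\dot{\mathcal K}$ is a positive analytic multiple of $-\dot g_{ab}p^ap^b$.

**A necessary condition.** Suppose that a family as in the theorem exists for a cloud $F$ supported near $z_0$, with $\partial_QF\ne0$ on $\mathcal T$. Let $\dot h=\lim h_\delta/\delta$, and fix $\eta$.

By the twist condition and the intermediate value theorem, there are $I_\delta\to I_0$ such that the orbit starting at $(\eta,I_\delta)$ has $\varphi_2=\eta+2\pi q\alpha$ at time $2\pi q$. The function $f_\delta$ is conserved and is strictly monotone in $I$ near $\mathcal T$. So $I$ also returns to its initial value. Its increment equals $-\delta\mathcal M[\dot h]'(\eta)+o(\delta)$. Hence $\mathcal M[\dot h]$ is constant.

The variation $\dot h$ solves the linearisation of (5.6), with source $S[F]$ given by (5.7) at $h=0$. This system is elliptic with analytic coefficients. Its homogeneous solutions are analytic, and its adjoint has no compactly supported kernel. On a fixed relatively compact neighbourhood of the supports, it therefore has a bounded right inverse $\mathbf G:H^{-3/2}\to H^{1/2}$. It follows that $\mathcal M_F:=\mathcal M[\mathbf GS[F]]$ must be analytic in $\eta$.

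**A singular ring.** Let $F_0$ be the Dirac mass at $z_0$, with four-momentum $p_0$. Then $\mathcal R$ is a positive multiple of $(p_0\otimes p_0+\frac12g_K)\delta_{\xi_0}$. From (5.1)–(5.4), the corresponding variation is
$$\dot g=-c\,(p_0\otimes p_0+\tfrac12g_K)\log|\xi-\xi_0|+\text{a term in }W^{2,3/2},\qquad c>0,$$
and it is smooth away from $\xi_0$.

We have $g_K(p_0,p)^2-\frac12>0$ on the mass shell. Also, the projection of $\mathcal T$ is a local diffeomorphism over $\xi_0$. So each passage of an orbit through $\xi_0$ contributes a corner $c_j|\eta-\eta_j|$ to $\mathcal M_{F_0}$, with $c_j>0$, up to a $C^1$ term. Thus $\mathcal M_{F_0}\notin C^1$. Consequently its Fourier coefficients satisfy $|\widehat{\mathcal M}_{F_0}(k)|\ge|k|^{-3}$ for infinitely many $k$.

**Smoothing.** Near $z_0$, let $F_\epsilon\in\mathcal W$ be the function
$$\chi\big((L-L_0)/\epsilon\big)\,\chi\big((H_K-E_c(L))/\epsilon^2\big),$$
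normalised to have integral $1$, where $\chi\ge0$ is a bump function. It is supported within $O(\epsilon)$ of $z_0$. Since $H^{3/2}\subset C^{1/2}$, we have $\|S[F_\epsilon]-S[F_0]\|_{-3/2}\le C\epsilon^{1/2}$.

The projection of the angle measure on $\mathcal T$ has an $L^{4/3}$ density, and $H^{1/2}\subset L^4$. Hence all Fourier coefficients of $\mathcal M_{F_\epsilon}-\mathcal M_{F_0}$ are $O(\epsilon^{1/2})$.

Take $\epsilon=|k|^{-8}$. Then $|\widehat{\mathcal M}_{F_\epsilon}(k)|\ge\frac12|k|^{-3}$ for infinitely many $k$, while each seminorm of $F_\epsilon$ grows only polynomially in $|k|$. So the functionals $F\mapsto e^{\sqrt{|k|}}\widehat{\mathcal M}_F(k)$ are not equicontinuous on $\mathcal W$. By the Banach–Steinhaus theorem there is $F'\in\mathcal W$ for which $\mathcal M_{F'}$ is not analytic.

Finally, let $F''$ be a smooth cloud, supported near $z_0$, which equals $1+Q$ on $\mathcal O$. For large $c$, the function $F=F'+cF''$ is a cloud with $\partial_QF\ne0$ on $\mathcal T$. The function $\mathcal M_F$ is analytic for at most one value of $c$. Any other large value gives the required cloud. ∎
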